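\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[centering]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lem}[theor]{Lemma}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{defi}[theor]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theor]{Remark}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\VV}{\mathbb V}
\newcommand{\WW}{\mathbb W}
\newcommand{\G}{\mathbf G}
\newcommand{\M}{\mathbf M}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fz}{\mathfrak z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\HL}{\mathrm{HL}}
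\newcommand{\pos}{\mathrm{pos}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{An effective dichotomy for the positive dimensional Hodge locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\VV$ be a polarizable variation of $\ZZ$-Hodge structures with simple adjoint Mumford--Tate group on a smooth quasi-projective variety $S$. Klingler and Otwinowska proved that the union of its strict special subvarieties of positive period dimension is algebraic or Zariski-dense. We show that in the second case no union is needed, and we give a rate: on any compact subset of $S$, a \emph{single irreducible} special subvariety, cut out by an integral Hodge tensor of norm at most $N$, is equidistributed up to an error $N^{-\delta}$. In suitable special cycles, all irreducible components but a proportion $N^{-\delta}$ (by volume) have this property.

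Nothing is assumed on the dimension of $S$, on the arithmeticity of the monodromy or on the degenerations of $\VV$, and simplicity can be dropped by working factorwise. The proof rests on a Bochner inequality for the foliation by real Hodge loci.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation: the components of the Hodge locus}
Let $\VV$ be a polarizable variation of $\ZZ$-Hodge structures ($\ZZ$VHS) on a smooth connected complex quasi-projective variety $S$. By Cattani, Deligne and Kaplan \cite{CDK}, the points where $\VV$ acquires exceptional Hodge tensors form a countable union of irreducible algebraic subvarieties, the strict special subvarieties. Those which the period map does not contract to a point are called \emph{positive dimensional}, and their union is written $\HL(S,\VV^\otimes)_\pos$. One calls $\VV$ \emph{non-product} if the adjoint group of its generic Mumford--Tate group is $\QQ$-simple.

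\begin{theor}[Klingler--Otwinowska {\cite[Theor.~1.5]{KO}}]\label{KO}
If $\VV$ is non-product, then $\HL(S,\VV^\otimes)_\pos$ is Zariski-dense in $S$ unless it is a finite union of strict special subvarieties.
\end{theor}

For arbitrary $\VV$ the same holds for the special subvarieties which are \emph{factorwise} positive dimensional, that is, contracted by none of the non-constant simple factors of the period map \cite[Theor.~1.3]{BKU}.

The dense case has since been much clarified. Baldi, Klingler and Ullmo \cite{BKU} showed that it occurs only in level at most two, and only through typical intersections. Khelifa--Urbanik \cite{KU} and Eterovi\'c--Scanlon \cite{ES} gave numerical criteria for analytic density. Tayou and Tholozan \cite{TT} proved that the transverse intersections of $S$ with an equidistributed sequence of Mumford--Tate subdomains equidistribute. See \cite{Kh} for mixed variations and \cite{BBDU} for typical points.

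These results concern unions of many special subvarieties. The intersection of $S$ with one Mumford--Tate subdomain could a priori break into many small components, each confined to a small part of $S$, and homogeneous dynamics on the period domain does not see this splitting. Individual components are understood when $S$ is itself a Shimura variety, by Clozel--Ullmo \cite{CU} (see \cite{EMV} for rates). They are also understood for the loci of covers of elliptic curves in $\mathcal M_g$, by Calsamiglia, Deroin and Francaviglia \cite{CDF}, who degenerate curves to prove connectedness. We study them for an arbitrary variation.

\subsection{Main result}
Let $\Theta$ be a non-zero closed positive real-analytic $(c,c)$-form on $S$, and let $K\subset S$ be compact.

\begin{defi}
An irreducible subvariety $Y\subset S$ of codimension $c$ is \emph{$\eps$-equidistributed on $K$} (for $\Theta$) if, for some $a>0$ and every $C^1$ form $\alpha$ supported in $K$,
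\[\Big|\,a\int_Y\alpha-\int_S\Theta\wedge\alpha\,\Big|\le\eps\,\|\alpha\|_{C^1}.\]
\end{defi}

Let $(\WW,Q)$ be a polarized finite sum of weight zero tensor constructions on $\VV$. We say that $Y$ has \emph{height at most $N$} (for $\WW$) if it is a component of the locus where an integral class $\lambda$ of $\WW$ with $Q(\lambda,\lambda)\le N$ is a Hodge class.

\begin{theor}\label{main}
Let $\VV$ be a non-product polarizable $\ZZ$VHS on $S$. Either $\HL(S,\VV^\otimes)_\pos$ is a finite union of strict special subvarieties, or there exist $\Theta$ and $\WW$ with the following property. For every compact $K\subset S$ there is $\delta>0$ such that, for all large $N$, some strict positive dimensional special subvariety of height at most $N$ is $N^{-\delta}$-equidistributed on $K$ and passes within $N^{-\delta}$ of every point of $K$.

The same holds for every polarizable $\ZZ$VHS if ``positive dimensional'' is read factorwise in both alternatives.
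\end{theor}

In the second alternative, therefore, any finitely many non-empty open subsets of $S$ are met by one irreducible strict special subvariety. The rate is optimal up to the value of $\delta$, since a subvariety of height at most $N$ has volume $N^{O(1)}$ in $K$.

In fact most components have this property. Let $\G=\G_1\times\dots\times\G_r$ be the adjoint generic Mumford--Tate group, decomposed into $\QQ$-simple factors. Put $G=\G(\RR)^+$, with Lie algebra $\fg$, and let $D=D_1\times\dots\times D_r$ be the Mumford--Tate domain. After a finite \'etale cover, the monodromy lies in an arithmetic subgroup of $\G(\QQ)\cap G$. Let $\Phi:\tilde S\to D$ be the period map on the universal cover, and $n$ its generic rank.

A \emph{Hodge subdatum} $(\M,D_M)$ consists of a connected reductive $\QQ$-subgroup $\M\subset\G$ and the orbit $D_M=\M(\RR)^+o$ of a point $o\in D$ which factors through $\M_\RR$. Let $\fm_1\subset\fg$ be the real subalgebra whose complexification is generated by the Hodge components of $\operatorname{Lie}\M_\CC$ of type other than $(0,0)$.

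\begin{defi}\label{moving}
The subdatum $(\M,D_M)$ is \emph{moving} if:
\begin{itemize}
\item[(a)] the codimension $c$ of $D_M$ in $D$ satisfies $0<c<n$;
\item[(b)] each projection $D_M\to D_i$ is an immersion;
\item[(c)] the centralizer $\fz$ of $\fm_1$ in $\fg$ is of type $(0,0)$ at $o$.
\end{itemize}
\end{defi}

Condition (a) says that the expected period dimension of the intersections is positive. Condition (b) is empty if $\G$ is simple. Condition (c) holds if $\M$ is semisimple, and also if $\G$ is simple and $c$ is minimal (Lemma \ref{group}).

Fix a moving subdatum. Let $H$ be the identity component of the normalizer of $\fm_1$ in $G$. The space $X=G/H$, with base point $v_0$ and invariant measure $dv$, parametrizes the real translates $D_v=gD_M$, where $v=gv_0$. We take for $\Theta$ the associated pull-push form of \cite{TT}, recalled in Section \ref{notation}. A monodromy-invariant Radon measure $\nu$ on $X$ is \emph{$\rho$-spread} if
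\[\nu\big(g\cdot B(v_0,\rho)\big)\le\rho^{\dim X}\qquad\text{for all $g\in G$ with }\|g\|\le1/\rho .\]
Here the ball refers to a fixed Riemannian metric, and $\|g\|$ is the operator norm on $\fg$.

Suppose that $\nu$ is supported on a discrete set of points $v$ for which $D_v$ is the domain of a Hodge subdatum. Give the weight $\nu(v)$ to each irreducible component of $\Phi^{-1}(D_v)$ along which $\Phi$ is generically transverse to $D_v$. This descends to a locally finite cycle $Z(\nu)=\sum a_Y[Y]$ on $S$, whose components are special subvarieties of codimension $c$.

\begin{theor}\label{most}
Let $(\M,D_M)$ be moving and $K\subset S$ compact. There is $\delta>0$ such that, for all small $\rho$ and every $\rho$-spread $\nu$ as above, the components of $Z(\nu)$ which are not $\rho^\delta$-equidistributed on $K$ satisfy
\[\sum a_Y\vol(Y\cap K)\le\rho^\delta .\]
\end{theor}

The proof also applies to irrational $v$. The Zariski-closures of the corresponding transcendental loci were determined in \cite{KO}. We obtain their closures in the usual topology, almost surely.

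\begin{theor}\label{real}
Let $(\M,D_M)$ be moving. The foliation by the loci $\Phi^{-1}(D_v)$, defined in Section \ref{notation}, is ergodic. For almost every $v\in X$, each component of $\Phi^{-1}(D_v)$ has dense image in $S$.
\end{theor}

For $S=\mathcal M_g$ and the subdatum of $\cA_1\times\cA_{g-1}$, this is the isoperiodic foliation modulo $\mathrm{GL}_2^+(\RR)$, whose ergodicity is due to \cite{CDF} and Hamenst\"adt \cite{Ha}.

\begin{rem}
One would like to know that \emph{all but finitely many} maximal strict positive dimensional special subvarieties meet a given open set. We do not prove this: Theorem \ref{most} leaves exceptional components of polynomially small total volume. Like \cite{KO}, we say nothing about special subvarieties of period dimension zero.
\end{rem}

\subsection{Examples}

\subsubsection{Example 1: subvarieties of $\cA_g$}
The subdatum of $\cA_1\times\cA_{g-1}$ is semisimple of codimension $g-1$. Theorem \ref{most} and Lemma \ref{hecke} give the following.

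\begin{cor}
Let $S\subset\cA_g$, $g\ge2$, be a smooth Hodge-generic locally closed subvariety of dimension at least $g$ (with a level structure), and $K\subset S$ compact. There is $A>0$ such that, for all small $\eps$, some irreducible subvariety of $S$ passes within $\eps$ of every point of $K$ and parametrizes abelian varieties containing an elliptic curve of degree at most $\eps^{-A}$.
\end{cor}

\subsubsection{Example 2: Noether--Lefschetz loci}
Let $B$ be the space of smooth surfaces of degree $d\ge4$ in $\mathbb P^3$. Let $S\subset B$ be a smooth Hodge-generic subvariety of period dimension greater than $h^{2,0}=\binom{d-1}{3}$, for instance $B$ itself. The stabilizer of a class in the primitive cohomology lattice is a moving subdatum. Give each integral class with $0<Q(\lambda,\lambda)\le N$ the mass $N^{-b/2}$, where $b$ is the rank of the lattice. By counting lattice points in convex bodies, the resulting measure on $X$ tends to a multiple of $dv$, and up to a constant it is $N^{-\delta}$-spread. Hence:

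\begin{cor}
Let $Z_N$ be the sum, over these classes, of the generically reduced components of codimension $h^{2,0}$ of their Noether--Lefschetz loci in $S$. Let $K\subset S$ be compact with non-empty interior. For some $\delta>0$, all but a proportion $O(N^{-\delta})$ of the volume of $Z_N\cap K$ lies on irreducible components which are $N^{-\delta}$-equidistributed on $K$.
\end{cor}

\subsection{Ingredients and strategy for Theorem \ref{main}}
The loci $\Phi^{-1}(D_v)$ are the leaves of a singular foliation, transversally modelled on $X$, of a bundle $E\to S$ with compact fibers. A choice of components of $Z(\nu)$ is a function $f$ constant on the leaves. We must show that $f\nu$ is close to a multiple of $dv$.

We smooth $f\nu$ transversally by the Gaussian of variance $t$ for the Hodge metric, and integrate the leafwise Laplacian of the square of the result. This gives a differential inequality in $t$, which forces the transversal energy at scale $\sqrt t$ to be $O(t^{3/5})$. The singularities of the foliation and the cusps of $S$ are handled together, by the Schwarz lemma and Yomdin's quantitative Sard theorem. The Ax--Schanuel theorem shows that the energy controls all transversal directions. We then apply the inequality a second time, to the level sets of the smoothed function. A set with a genuine boundary has energy at least of order $t^{1/2}$, so these level sets are almost trivial.

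Variational formulas for the Hodge norm are a standard source of hyperbolicity since Forni \cite{Fo}. That expansion of covectors yields regularity is a theme of \cite{DD} for random diffeomorphisms. The last step is a quantitative form of the fact that indicator functions in $H^{1/2}$ are constant \cite{Br}.

\subsection{Organization of the paper}
Section \ref{notation} introduces the foliation and Section \ref{AS} proves that it is non-degenerate. Section \ref{charts} provides uniform charts, and Section \ref{bochner} the Bochner inequality. Theorems \ref{most} and \ref{real} are proved in Section \ref{proofmost}, and Theorem \ref{main} in Section \ref{final}.

\section{Some notation}\label{notation}
A moving subdatum is fixed until the end of Section \ref{proofmost}. Put $k=\dim_\CC S-c\ge1$ and $d=\dim_\RR X$.

\subsection{Notation for the transversal}
A point $z\in D$ gives a decomposition $\fg_\CC=\bigoplus\fg^p$, with $\fg^p$ of type $(p,-p)$, and a Hodge metric on $\fg$. The algebra $\fm_1$ is a semisimple ideal of $\operatorname{Lie}\M_\RR$, so the Lie algebra of $H$ is $\fm_1\oplus\fz$. By (c), $Ho=D_M$, and $H$ contains $M=\M(\RR)^+$ with compact quotient.

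For $v\in X$, let $\fh_v$ be the Lie algebra of its stabilizer and $\fq_v$ the orthogonal of $\fh_v$ for the Killing form. We identify $\fq_v$ with $T_vX$. For $z\in D_v$ both are Hodge substructures of $\fg$. We normalize $dv$ to be the volume of the Hodge metric on $\fq_v$.

\subsection{Notation for the foliation}
Set
\[\tilde E=\{(s,v)\in\tilde S\times X:\ \Phi(s)\in D_v\},\qquad\psi(s,v)=v,\qquad E=\pi_1(S)\backslash\tilde E .\]
The incidence variety $\{(z,v):z\in D_v\}$ is $G$-homogeneous, and fibers over $D$ with compact connected fibers. Hence $E$ is a connected real-analytic manifold of dimension $e=2k+d$, proper over $S$.

Fix a compactification of $S$ by a normal crossing divisor, and a K\"ahler form $\omega$ of Poincar\'e type on $S$. By the Schwarz lemma \cite{GS}, we may scale $\omega$ so that $\Phi$ is $1$-Lipschitz. Together with the homogeneous connection and the Hodge metric on the fibers, $\omega$ defines a metric of finite volume on $E$.

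At $x=(s,v)$, the map $d\psi$ is the sum of an isometry from the vertical space onto $\fq^0_{v,\RR}$ and of a $\CC$-linear map from $T_sS$ to the normal space of $D_v$. Its smallest singular value $\sigma(x)\le1$ therefore has multiplicity at least two. The open set $E^\reg=\{\sigma>0\}$ is the locus where $\Phi$ is transverse to $D_v$. Let $L_v$ be the part of $\psi^{-1}(v)$ where $\sigma>0$. The components of the $L_v$ are the \emph{leaves} of a foliation of $E^\reg$. They are horizontal lifts of complex submanifolds of dimension $k$, hence minimal submanifolds of $E$. We write $\Delta$ for their Laplacian.

Let $m$ be the measure on $E$ given locally by $\int_X\vol_{L_v}\,dv$. Its density is the Jacobian of $\psi$, which is at most $\sigma^2$:
\begin{equation}\label{jac}
\sigma^{-2}\,m\le\vol_E .
\end{equation}
Given an invariant measure $\nu$, a bounded Borel function $f$ and a compactly supported $2k$-form $\alpha$ on $E$, we define $\langle f\nu,\alpha\rangle$ locally as $\int_X\big(\int_{L_v}f\alpha\big)d\nu(v)$. The form $\Theta$ is the integral of $\psi^*dv$ along the fibers of $E\to S$. It is the pull-back of an invariant form on $D$, and $\int_S\Theta\wedge\alpha=\langle dv,\alpha\rangle$ for forms $\alpha$ on $S$.

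For $\xi\in T_sS$, write $d\Phi(\xi)=\theta_\xi+\bar\theta_\xi\in\fg$, where $\theta_\xi\in\fg^{-1}$ is $\CC$-linear in $\xi$. Let $A_\xi$ be the symmetric endomorphism of $\fq_v$ given by bracket with the $\fh_v$-component of $d\Phi(\xi)$. If $\xi$ is tangent to the leaf, then $d\Phi(\xi)\in\fh_v$. The symbol $\sum_\xi$ always denotes a sum over a real orthonormal basis of the tangent space of the leaf. Put
\[q_x(\eta)=\sum_\xi|A_\xi\eta|^2,\qquad\eta\in\fq_v\ \text{ or }\ \eta\in\fq_v^* .\]

Along a leaf the vector space $\fq_v$ is constant, and only its metric varies. The composition of a period map with the projection to the symmetric space of $G$ is pluriharmonic (see \cite{CT}). So if $F$ is a smooth function of the metric $|\cdot|$ on $\fq_v$, then along the leaf
\begin{equation}\label{harm}
\xi F=\frac{d}{dr}\Big|_{r=0}F(|e^{-rA_\xi}\cdot|),\qquad
\Delta F=\sum_\xi\frac{d^2}{dr^2}\Big|_{r=0}F(|e^{-rA_\xi}\cdot|).
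\end{equation}

\section{Functional transcendence for real Hodge loci}\label{AS}
We use the following case of the Ax--Schanuel theorem of Bakker and Tsimerman \cite[Theor.~1.1]{BT}. Suppose that the monodromy is Zariski-dense in $\G$, and let $W$ be an algebraic subvariety of the compact dual $\check D$. Then any component of $\Phi^{-1}(W)$ of codimension less than $\operatorname{codim}W$ projects into a strict weakly special subvariety of $S$.

\begin{lem}\label{ax}
Let $L$ be an irreducible analytic germ at a Hodge-generic point, with $\Phi(L)\subset D_v$, on which no factor $\Phi_i$ of $\Phi$ is constant. Then $\operatorname{codim}L\ge c$. If equality holds, $\Phi(L)$ is Zariski-dense in $\check D_v$.
\end{lem}

\begin{proof}
The algebraic monodromy group of a subvariety containing $L$ is normal in $\G$ \cite[Theor.~1]{An}. It is non-trivial on each factor by the theorem of the fixed part, so it equals $\G$. Hence $L$ lies in no strict weakly special subvariety. Apply Ax--Schanuel to the Zariski-closure of $\Phi(L)$.
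\end{proof}

Call $s$ \emph{general} if it is Hodge-generic and $d\Phi$ has rank $n$ at $s$. The other points lie in a countable union of submanifolds of real codimension at least two. Let $L$ be a component of $\Phi^{-1}(D_v)$ at a general point. Its codimension is at most $c<n$, so $\Phi$ is not constant on $L$. By (b), no $\Phi_i$ is constant on $L$. By Lemma \ref{ax}, $L$ has dimension $k$ and its image is Zariski-dense in $\check D_v$.

\begin{prop}\label{nondeg}
The analytic set $E\setminus E^\reg$ has codimension at least two. If $x\in E^\reg$ lies over a general point and $\eta\in\fq_v^*$ is non-zero, then $q_{x'}(\eta)$ does not vanish identically for $x'$ near $x$ on its leaf.
\end{prop}

\begin{proof}
If the first claim fails, $E\setminus E^\reg$ contains a submanifold of dimension at least $e-1$ on which $\psi$ has constant rank. This rank is at most $d-2$. The submanifold contains a point over a general point, and the fiber of $\psi$ through it has real dimension at least $2k+1$, a contradiction.

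For the second claim, identify $\eta$ with a vector of $\fq_v$ by the Killing form, and suppose that $A_\xi\eta=0$ along the leaf. Replacing $\xi$ by $i\xi$ shows that $\theta_\xi$ and $\bar\theta_\xi$ both kill $\eta$, hence each Hodge component $\eta^p$. The flat connection differs by $\theta+\bar\theta$ from a connection preserving types, so each $\eta^p$ is flat along the leaf. The condition $\eta^p\in F^p_z$ is algebraic in $z$, and therefore holds on all of $\check D_v$. Differentiating it gives $[\fh_v^j,\eta^p]=0$ for $j<0$. Conjugation gives the same for $j>0$. Thus $\eta$ centralizes the conjugate of $\fm_1$ attached to $v$, so $\eta\in\fh_v\cap\fq_v=0$.
\end{proof}

In particular $E^\reg\ne\emptyset$ and $\Theta\neq0$. Griffiths transversality at a point of $E^\reg$ shows that $\fq^p=0$ for $|p|\ge2$. So $\fq=\fq_0\oplus\fq_1$, where $\fq_0=\fq^0_\RR$ and $\fq_1\simeq\fq^{-1}$ is a Hermitian space. Each $A_\xi$ exchanges the two summands, and so has trace zero. The next identity is the source of the power saving.

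\begin{lem}\label{sos}
For $\eta=\eta_0+\eta_1\in\fq_0\oplus\fq_1$,
\begin{multline*}
|\eta|^2q_x(\eta)-\frac54\sum_\xi\langle A_\xi\eta,\eta\rangle^2\\
=\sum_\xi\Big(|\eta_0\wedge A_\xi\eta_1|^2+|\eta_0\otimes A_\xi\eta_0-A_\xi\eta_1\otimes\eta_1|^2+|\eta_1\wedge_\CC A_\xi\eta_0|^2\Big).
\end{multline*}
\end{lem}

\begin{proof}
Put $p_\xi=\langle A_\xi\eta_0,\eta_1\rangle=\frac12\langle A_\xi\eta,\eta\rangle$. Since $A_\xi\eta_0$ is $\CC$-linear in $\xi$, the three squares equal
\begin{gather*}
|\eta_0|^2|A_\xi\eta_1|^2-p_\xi^2,\qquad
|\eta_0|^2|A_\xi\eta_0|^2+|\eta_1|^2|A_\xi\eta_1|^2-2p_\xi^2,\\
|\eta_1|^2|A_\xi\eta_0|^2-p_\xi^2-p_{i\xi}^2 .
\end{gather*}
The leaf is complex, so $\sum_\xi p_{i\xi}^2=\sum_\xi p_\xi^2$.
\end{proof}

\section{Uniform charts and transport between leaves}\label{charts}

\subsection{Charts}
Fix a base point of $E$. In what follows, $C$ denotes constants independent of the chart.

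\begin{lem}\label{atlas}
There are countably many analytic local diffeomorphisms $\iota_a:E_a\to E$, where $E_a$ is the unit ball of $\RR^e$, together with smooth functions $\varphi_a\ge0$ supported in the ball $E_a(\frac12)$ of radius $\frac12$, weights $\mu_a\in(0,1]$ and elements $g_a\in G$, such that:
\begin{enumerate}
\item $\sum\mu_a\iota_{a*}\varphi_a=1$ is a locally finite sum, $\sum\mu_a\iota_{a*}1\le C$, and $\sum\mu_a^{1/2}<\infty$.
\item The distance $\ell_a$ from the base point to the chart satisfies $\ell_a\le C(1-\log\mu_a)$ and $\log\|g_a\|\le C(1+\ell_a)$.
\item On a lift of $E_a$, the map $g_a\psi$ takes values in one of finitely many relatively compact, volume-preserving analytic coordinate charts of $X$. We write it as $\psi:E_a\to\RR^d$. The metric of $E$ and the Hodge metrics on $\RR^d$ are uniformly equivalent to the Euclidean ones. These metrics, and $\psi$, $\omega$, $A$, $\varphi_a$, have uniformly bounded derivatives of each order.
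\end{enumerate}
\end{lem}

\begin{proof}
For a boundary coordinate $\exp(2\pi i\tau)$, use the charts $\tau=2^j(3\zeta+4i)$ with $|\Re\zeta|,|\Im\zeta|<1$, and give them the weights $2^{-j}$. In these quasi-coordinates $\omega$ has uniformly bounded geometry \cite{Ko}. Choose non-negative $b_1\in C_c^\infty(-1,1)$ and $b_2\in C_c^\infty(2,6)$ with $\sum_lb_1(x+l)=1$ and $\sum_jb_2(2^{-j}y)=1$. The functions
\[2^{-j}\,b_1(2^{-j}\Re\tau)\,b_2(2^{-j}\Im\tau)\]
push forward to a partition of unity. Taking products, and using a partition of unity on the compactification, we get charts of $S$ satisfying (1) and the first half of (2).

Lift each chart to $\tilde S$ as near the base point as possible, and let $g_a$ move the image of its center to $o$. Since $\Phi$ is Lipschitz, (2) holds and the holomorphic maps $g_a\Phi$ take values in a fixed compact set. Their derivatives are uniformly bounded on smaller charts. It remains to cover the part of $E$ above each smaller chart by a bounded number of small balls.
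\end{proof}

Since the leaves are minimal, $|\Delta\varphi_a|\le C$. We write $\nu_a$ for the measure $g_{a*}\nu$ in the chart of $X$.

\subsection{Near-critical values}
In a chart $a$, call $v\in\RR^d$ \emph{$\eps$-safe} if its distance from $\psi(\{\sigma\le\eps\})$ exceeds $\eps$. Let $Z_a(\eps)$ be the $3\eps$-neighborhood of $\psi(\{\sigma\le\eps\})$.

\begin{lem}\label{sard}
The set $Z_a(\eps)$ is covered by $C\eps^{3/2-d}$ balls of radius $\eps$, and $m(\psi^{-1}Z_a(\eps))\le C\eps^{3/2}$.
\end{lem}

\begin{proof}
Consider a map from the unit ball of $\RR^e$ to $\RR^d$ with bounded $C^r$ norm. Yomdin's theorem \cite[Theor.~1.1]{Yo} states that its values at the points where the singular values are at most $\Lambda_1\ge\dots\ge\Lambda_d$ are covered by
\[C\sum_{i=0}^d\Lambda_1\cdots\Lambda_i\,\eps^{-i-(e-i)/r}\]
balls of radius $\eps$. Here $\Lambda_{d-1}=\Lambda_d=C\eps$ and $r$ is arbitrary. So $C_\kappa\eps^{2-\kappa-d}$ balls suffice, for any $\kappa>0$.

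Now cut $E_a$ into $O(\eps^{-e\kappa})$ cubes of side $\eps^\kappa$. On each cube, $\psi$ is within $C\eps^2$ in $C^1$ norm of a Taylor polynomial of bounded degree. The regular fibers of this polynomial have bounded volume. The coarea formula for these polynomials gives
\[m(\psi^{-1}Z_a(\eps))\le C\eps^{-e\kappa}\eps^{2-\kappa}+C\eps^2 .\]
Take $\kappa$ small.
\end{proof}

If $v$ is $\eps$-safe, then $L_v\cap E_a(\frac23)$ is covered by $C\eps^{-e}$ leaf discs of radius $\eps/C$, uniformly bi-Lipschitz to Euclidean discs. Hence, for every Borel set $W\subset\RR^d$ and every $\eps$,
\begin{equation}\label{preim}
m\big(E_a(\tfrac23)\cap\psi^{-1}W\big)\le C\eps^{3/2}+C\eps^{-e}\vol W .
\end{equation}

\subsection{Transport}
For $x=(s,v)\in E^\reg$ and $w\in\fq_v$, lift the path $\exp(rw)v$, $0\le r\le1$, to a path in $E^\reg$ starting at $x$ and orthogonal to the leaves. Let $x\cdot w$ be its endpoint. Fix $r_0>0$ so small that paths of length $r_0$ have Euclidean length less than $1/20$ in every chart. For a function $f$ on $E$, we agree that
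\[f(x\cdot w)=0\quad\text{unless the lift exists and has length at most }r_0 .\]
This forces $|w|\le Cr_0$. We may assume that $w\mapsto\exp(w)v$ is a diffeomorphism in that range.

Let $t$ be small, and put $\eps=t^{2/5}$. Suppose that $x\in E_a(\frac34)$, that $\psi(x)$ is $\eps$-safe, and that $v'=\exp(w)\psi(x)$ is within $Ct^{9/20}$ of $\psi(x)$. The path avoids $\psi(\{\sigma\le\eps\})$, so its lift exists and has length $O(t^{1/20})$. For fixed $v'$, the endpoint varies continuously with $x$ inside $L_{v'}$. Consequently, for fixed $v'$:
\begin{equation}\label{locconst}
\text{if $f$ is locally constant on $L_{v'}$, then $f(x\cdot w)$ is locally constant in $x$.}
\end{equation}
Here $x$ may move in all directions, and not only along its leaf.

\section{A Bochner inequality}\label{bochner}

\subsection{Statement}
Let $f:E\to[-1,1]$ be Borel, let $\nu$ be an invariant Radon measure, and let $0<\tau<1$. We assume that, in every chart on which $f$ is not identically zero,
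\begin{equation}\label{frost}
\nu_a(B(v,\sqrt\tau))\le C\tau^{d/2}\qquad\text{for all }v .
\end{equation}
Put $\kappa_t(y)=t^{-d/2}\exp(-|y|^2/C_0t)$, with $C_0$ large. In these charts, $\int\kappa_t(v'-v)\,d\nu_a(v')\le C$ for $\tau\le t\le1$.

Choose Borel sets $W_a\subset\RR^d$ such that $f$ is locally constant on $L_v\cap E_a(\frac23)$ for $v\notin W_a$. Define the \emph{defect} $\beta=\sum\mu_a\beta_a$, where
\[\beta_a=\sup_{\tau\le t\le1}\int_{E_a(1/2)}\int_{W_a}\kappa_t(v'-\psi(x))\,d\nu_a(v')\,dm(x).\]

Let $\gamma_t(w)=\gamma_{t,x}(w)=(2\pi t)^{-d/2}e^{-|w|^2/2t}$ be the Gaussian on $\fq_v$ for the Hodge metric at $x$. Define
\[u_p(x)=(-\sqrt t)^p\int f(x\cdot w)\,\nabla^p\gamma_t(w)\,d\nu(\exp(w)v)\ \in\ \operatorname{Sym}^p\fq_v .\]
These are the normalized transversal derivatives of a smoothing of $f\nu$. They do not depend on a chart, and they are uniformly bounded for $\tau\le t\le1$. Writing a colon for contraction, set
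\[P_t=\sum_\xi|A_\xi u_1|^2,\qquad P'_t=\sum_\xi(A_\xi:u_2)^2 .\]

\begin{prop}\label{energy}
For $\tau\le t\le1$,
\[\int_E(P_t+P'_t)\,dm\le C\big((\tau/t)^{1/4}+t^{3/5}+\beta\big).\]
\end{prop}

\subsection{Two integrations by parts}
The Gaussian of the metric $|e^{-rA}\cdot|$ has covariance $te^{2rA}$. Therefore \eqref{harm} gives
\begin{equation}\label{heat}
\xi\gamma_t=tA_\xi:\nabla^2\gamma_t,\qquad
\Delta\gamma_t=\sum_\xi\big(t^2(A_\xi:\nabla^2)^2+2tA_\xi^2:\nabla^2\big)\gamma_t .
\end{equation}
Thus, if only the Gaussians are differentiated, $\frac12\Delta(u_0^2)$ becomes
\[\cD_t=P'_t+u_0\sum_\xi\big((A_\xi\otimes A_\xi):u_4+2A_\xi^2:u_2\big).\]

A \emph{quadratic expression} is a finite sum of terms $\sum_\xi B(A_\xi)(u_p,u_{p'})$ with $p+p'$ even. Here $B(A)$ is a bilinear form, quadratic in $A$, built from the metric and the Hodge decomposition of $\fq$. The \emph{symbol} of the expression is the polynomial in $\eta\in\fq$ obtained by substituting $(i\eta)^{\otimes p}$ for $u_p$ and $(-i\eta)^{\otimes p'}$ for $u_{p'}$.

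\begin{lem}\label{parts}
Let $\cQ$ be either $\cD_t$ or a quadratic expression with zero symbol. Then $\int_E\cQ\,dm=O(t^{3/5}+\beta)$ for $\tau\le t\le1$.
\end{lem}

\begin{proof}
We may assume that $t$ is small. Work in a chart $a$. With $v=\psi(x)$ and $v_i=\exp(w_i)v$, we have
\[\cQ(x)=\iint f(x\cdot w_1)f(x\cdot w_2)\,K(x,w_1,w_2)\,d\nu_a(v_1)\,d\nu_a(v_2).\]
The kernel $K$ is $\gamma_t(w_1)\gamma_t(w_2)$ times an even polynomial in $(w_1,w_2)/\sqrt t$. We may take it symmetric in $w_1,w_2$.

Put $\eps=t^{2/5}$. Choose a smooth function $\chi:\RR^d\to[0,1]$ supported on the $\eps$-safe values, equal to $1$ outside $Z_a(\eps)$, and with $|\nabla^j\chi|\le C\eps^{-j}$. We modify $\int\varphi_a\cQ\,dm$ in three ways.
\begin{itemize}
\item We insert $\chi(v)$. This costs $O(t^{3/5})$ by Lemma \ref{sard}.
\item We discard the $v_i\in W_a$. This costs $O(\beta_a)$.
\item We insert smooth cutoffs to $|v_i-v|\le2t^{9/20}$. These cutoffs and their derivatives only cost Gaussian tails, which are smaller than any power of $t$. We omit them from the notation.
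\end{itemize}
Now fix $v_1,v_2$. By \eqref{locconst}, the function $F(x)=f(x\cdot w_1)f(x\cdot w_2)$ is locally constant near the support of the integrand.

\smallskip\noindent
\emph{Case 1: $\cQ=\cD_t$.}
By \eqref{heat}, $K=\frac12\Delta(\gamma_t(w_1)\gamma_t(w_2))$. For safe $v$, the function $\varphi_a$ has compact support on $L_v$, so Green's formula moves $\Delta$ onto $\varphi_a$. Undoing the three modifications, we get
\[\int\varphi_a\cD_t\,dm=\frac12\int u_0^2\,\Delta\varphi_a\,dm+O(t^{3/5}+\beta_a).\]
Multiply by $\mu_a$ and sum over $a$. The main terms cancel, because $u_0$ is a function on $E$ and $\sum\mu_a\iota_{a*}\Delta\varphi_a=0$.

\smallskip\noindent
\emph{Case 2: the symbol vanishes.}
Put $\bar v=(v_1+v_2)/2$, $y=\bar v-v$ and $y'=v_2-v_1$. Expand $w_i$ to second order in $v_i-v$. This gives
\[K=t^{-d}\big(K_0+\sqrt t\,K_1\big)\big(x,y/\sqrt t,y'/\sqrt t\big)+O\big(t\,\kappa_t(y)\kappa_t(y')\big),\]
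where $K_0$ and $K_1$ are polynomials times $\exp(-|y|_x^2-|y'|_x^2/4)$. In the pair $(y,y')$, $K_0$ is even and $K_1$ is odd. By symmetry, both are even in $y'$. Hence $K_0$ is even in $y$ and $K_1$ is odd in $y$. Moreover $\int K_0\,dy=0$, because the Fourier transform of this integral in $y'$ is the symbol times $e^{-|\eta|^2}$. Expanding in Hermite functions of $y$, we see that $K_0$ is a sum of second $y$-derivatives and $K_1$ is a sum of first $y$-derivatives.

The coefficients have the form $\sum_\xi b(\xi,\xi)$, where $b$ is a symmetric form on $T_sS$ with uniformly bounded derivatives in $x$. On a leaf, $\sum_\xi b(\xi,\xi)\vol_{L_v}$ is the restriction of the smooth form $\tilde b\wedge\omega^{k-1}/(k-1)!$, where $\tilde b(\xi,\xi')=b(i\xi,\xi')-b(\xi,i\xi')$. So, apart from the $O(t)$ remainder, we must estimate terms
\[I=t\int\chi(v)\,(\partial_y^JM)(v,\bar v-v)\,dv,\qquad M(v,y)=\int_{L_v}F\alpha_y,\qquad|J|\in\{1,2\}.\]
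Here $\alpha_y$ is a $2k$-form supported in $\operatorname{supp}\varphi_a$, with $\|\alpha_y\|_{C^2}\le C\kappa_t(y)\kappa_t(y')$. The total $v$-derivative of a function of $(v,\bar v-v)$ integrates to zero. Hence
\[I=t\int\big(\partial_v^J(\chi M)\big)(v,\bar v-v)\,dv .\]

Let $V_j$ be the lift of $\partial/\partial v_j$ orthogonal to the leaves. Then $|V_j|\le C\sigma^{-1}$ and $|\nabla V_j|\le C\sigma^{-2}$. Cartan's formula gives
\begin{equation}\label{cartan}
\partial_{v_j}\int_{L_v}F\alpha=\int_{L_v}F\,\iota_{V_j}d\alpha .
\end{equation}
So the first and second $v$-derivatives of $M$ are bounded by $C\|\alpha_y\|_{C^2}$ times $\int_{L_v}\sigma^{-1}$ and $\int_{L_v}\sigma^{-3}$ respectively. On the support of $\chi$ we have $\sigma>\eps$. Integrating over $v_1,v_2$, and using \eqref{jac} and Lemma \ref{sard}, we obtain
\[\iint|I|\,d\nu_a\,d\nu_a\le Ct\Big(\eps^{-2}m(\psi^{-1}Z_a(\eps))+\eps^{-1}\int_{E_a}\sigma^{-2}dm\Big)\le Ct/\eps=Ct^{3/5}.\]
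It remains to sum over $a$ with the weights $\mu_a$.
\end{proof}

\subsection{Proof of Proposition \ref{energy}}
Each tensor squared in Lemma \ref{sos} is a linear function of $\eta\otimes\eta$. Substituting $u_2$ for $\eta\otimes\eta$ gives a quadratic expression $R_t\ge0$. The heat equation gives $2t\partial_tu_1=u_1+\operatorname{tr}u_3$, so $t\partial_tP_t$ is a quadratic expression as well. With $q=q_x(\eta)$ and $q'=\sum_\xi\langle A_\xi\eta,\eta\rangle^2$, the symbols are:
\[
\begin{array}{c|c|c|c|c}
P_t&P'_t&\cD_t&t\partial_tP_t&R_t\\\hline
q&q'&2q'-2q&q-|\eta|^2q&|\eta|^2q-\frac54q'
\end{array}
\]
Hence $t\partial_tP_t+\frac14P_t+R_t+\frac58\cD_t$ has zero symbol. By Lemma \ref{parts}, the function $\mathcal E(t)=\int P_t\,dm$ satisfies
\[t\,\mathcal E'(t)+\tfrac14\mathcal E(t)\le C(t^{3/5}+\beta).\]
Since $\mathcal E(\tau)\le C$, integrating the derivative of $t^{1/4}\mathcal E(t)$ gives the bound for $P_t$. The bound for $P'_t$ follows, because $P'_t-P_t-\frac12\cD_t$ has zero symbol.\qed

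\section{Proof of Theorems \ref{most} and \ref{real}}\label{proofmost}

\begin{prop}\label{key}
Let $K\subset E$ be compact. There are $C,\delta>0$ with the following property. For all small $\rho$, every $\rho$-spread $\nu$, and every Borel function $f:E\to[-1,1]$ constant on the leaves, there is $a_f\in\RR$ such that
\[|\langle f\nu,\alpha\rangle-a_f\langle dv,\alpha\rangle|\le C\rho^\delta\|\alpha\|_{C^1}\]
for all $2k$-forms $\alpha$ supported in $K$.
\end{prop}

\begin{proof}
Constants may now depend on $K$. The letter $\delta$ stands for various positive exponents, independent of $\rho$, $\nu$ and $f$. The facts we use about subanalytic sets can be found in \cite{DM}.

\smallskip\noindent
\emph{Step 1: smoothing.}
Consider the ball of radius $\delta\log(1/\rho)$ about the base point. If $\delta$ is small, every chart meeting this ball has $\|g_a\|\le\rho^{-1/2}$, and so satisfies \eqref{frost} with $\tau=\rho^2$. Replace $f$ by zero outside the ball; this does not change it near $K$.

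Call a chart \emph{straddling} if it meets both the ball and its complement. By Lemma \ref{atlas}, the straddling charts have total weight $O(\rho^\delta)$. Take $W_a=\RR^d$ for these charts and $W_a=\emptyset$ for the others. Fix $t_1=\rho^\delta$, with $\delta\le\frac12$ so small that this total weight is $O(t_1)$. Proposition \ref{energy} gives $\int P'_{t_1}dm\le Ct_1^{3/5}$.

Let $\bar f$ be defined as $u_0$ for $t=t_1$, with a smooth cutoff to $|w|\le2t_1^{9/20}$ inserted. Then $|\bar f|\le C$. In a non-straddling chart, \eqref{locconst} and \eqref{heat} show that $\bar f$ is smooth along the $t_1^{2/5}$-safe fibers in $E_a(\frac34)$. There its leafwise gradient is bounded, with squared norm $P'_{t_1}+O(t_1)$.

Let $h$ be the minimum of $1$ and the norm of the leafwise gradient of $\bar f$, with $h=1$ where this gradient does not exist. By Lemma \ref{sard}, $\int_Eh^2dm\le Ct_1^{3/5}$. Therefore
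\begin{equation}\label{grad}
\sum_a\mu_a\int_{E_a}h\,dm\le Ct_1^{3/10}.
\end{equation}

\smallskip\noindent
\emph{Step 2: level sets.}
For $b\in[-C,C]$, let $f_b$ be the indicator function of $\{\bar f>b\}$. Let $\eps\ge t_1^{2/5}$. In a non-straddling chart, let $W_a(b)$ consist of the $v$ which are not $\eps$-safe, together with those for which $\bar f$ takes the value $b$ on $L_v\cap E_a(\frac23)$. In a straddling chart, let $W_a(b)=\psi(E_a)$. Then $f_b$ is locally constant on $L_v\cap E_a(\frac23)$ for $v\notin W_a(b)$.

By the Poincar\'e inequality, a $C$-Lipschitz function on a $2k$-disc of radius at most $1$ has oscillation at most $C\|\nabla\|_{L^1}^{1/(2k+1)}$. Apply this to the $C\eps^{-e}$ discs covering a safe fiber. In a non-straddling chart we obtain
\[\int\vol W_a(b)\,db\le C\eps^{3/2}+C\eps^{-e}\Big(\int_{E_a}h\,dm\Big)^{1/(2k+1)} .\]
Take for $\eps$ a small power of $t_1$. By \eqref{grad} and Jensen's inequality, $\sum\mu_a\int\vol W_a(b)\,db\le Ct_1^\delta$.

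Let $\beta_a(b)$ be the defects of $f_b$ for the measure $dv$. Applying \eqref{preim} to the translates of $W_a(b)$ bounds them independently of $\tau$. So for some $T=t_1^\delta$ with $\delta\le\frac12$,
\begin{equation}\label{defect}
\sum_a\mu_a\int\big(\vol W_a(b)+\beta_a(b)\big)\,db\le CT .
\end{equation}
Apply Proposition \ref{energy} to $f_b$ and $dv$, and let $\tau\to0$. We get
\begin{equation}\label{second}
\iint P_t[f_b]\,dm\,db\le C(t^{3/5}+T)\qquad(0<t\le1).
\end{equation}

\smallskip\noindent
\emph{Step 3: $\bar f$ is almost constant on flow boxes.}
Fix a chart $a$ and a closed ball $U\subset\{\varphi_a>0\}$. For $x\in U\cap E^\reg$, put
\[\varsigma(x)=\min_{|\eta|=1}\ \sup\{q_{x'}(\eta):\ \psi(x')=\psi(x),\ |x'-x|<\sigma(x)/C\},\]
where $\eta$ ranges over the covectors of $\RR^d$. In this definition we compute $\sigma$ and $q$ with the Euclidean metric of $E_a$, which only changes them by bounded factors.

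The function $\sigma\varsigma$, extended by zero, is subanalytic and lower semicontinuous. By Proposition \ref{nondeg}, its zero set $\Sigma$ has codimension at least two. Its minimum on the points at distance at least $\eps$ from $\Sigma$ is a positive subanalytic function of $\eps$, hence is at least $\eps^C/C$. We write $\Lambda$ for any quantity bounded by $C\eps^{-C}$. This new $\eps$ will be a very small power of $T$.

Around a point at distance at least $\eps$ from $\Sigma$, there are thus coordinates $(y,v)\in O\times B$ with $v=\psi$ and with the following properties. The balls $O$ and $B$ have radii at least $1/\Lambda$. The coordinate changes have $C^2$ norm at most $\Lambda$. Finally,
\begin{equation}\label{elliptic}
\int_{O/2}q_{(y,v)}(\eta)\,dy\ge|\eta|^2/\Lambda\qquad(v\in B).
\end{equation}

Put $F_b(v)=f_b(0,v)$, extended by zero outside $B$. Then $f_b(y,v)=F_b(v)$ unless $v\in W_a(b)$. So for $x=(y,v)$ in the half box, the covector $u_1$ attached to $f_b$ is
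\[u_1(x)=\sqrt t\,d(F_b*\gamma_{t,x})(v)+O\big(\Lambda\sqrt t+1_{W_a(b)}*\kappa_t(v)\big).\]
Let $F_{b,t}$ be the convolution of $F_b$ with the Euclidean Gaussian of variance $Ct$. For $C$ large, this Gaussian equals $\gamma_{t,x}*\gamma'_{t,x}$, where $\gamma'_{t,x}$ is a Gaussian of covariance comparable to $t$. By Jensen's inequality,
\[t\,q_x(dF_{b,t}(v))\le\int\gamma'_{t,x}(v-v')\,q_x\big(\sqrt t\,d(F_b*\gamma_{t,x})(v')\big)\,dv' .\]
Replacing $x$ by $(y,v')$ in the last factor changes its square root by $O(\Lambda|v-v'|)$. Integrate over $y$, $v$ and $b$, and use \eqref{defect}, \eqref{second} and \eqref{elliptic}. This gives
\begin{equation}\label{sobolev}
t\,\|dF_{b,t}\|^2\le\Lambda(t^{3/5}+T).
\end{equation}
Here and below, norms are taken in $L^2(db\,dv)$, over a ball which we shrink by a fixed factor when necessary.

By the heat equation, $\partial_tF_{b,t}$ is the convolution of $dF_{b,t/2}$ with a kernel bounded by $Ct^{-1/2}$ times a Gaussian of variance comparable to $t$. Hence
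\[\|\partial_tF_{b,t}\|\le\Lambda t^{-1}(t^{3/10}+T^{1/2}).\]
Moreover $\bar f$ is $\Lambda t_1^{-1/2}$-Lipschitz on the half box, and
\[\int|F_b(v)-F_b(v')|^2db=|\bar f(0,v)-\bar f(0,v')| .\]
Therefore $\|F_b-F_{b,t_1^2}\|^2\le\Lambda t_1^{1/2}$. Integrating in $t$ from $t_1^2$ to $T$, and using \eqref{sobolev} at $t=T$, we find
\[\|F_b-F_{b,T}\|\le\Lambda T^{3/10},\qquad\|dF_{b,T}\|\le\Lambda T^{-1/5}.\]

We now use that $F_b$ takes only the values $0$ and $1$. Let $\phi(u)=3u^2-2u^3$. Since $0\le F_{b,T}\le1$, we have
\[|\phi'(F_{b,T})|\le6|F_{b,T}-F_b|,\qquad|\phi(F_{b,T})-F_b|\le2|F_{b,T}-F_b| .\]
By Cauchy--Schwarz, $\iint|d\phi(F_{b,T})|\,dv\,db\le\Lambda T^{1/10}$. Apply the Poincar\'e inequality for each $b$, and integrate over $b$. Together with \eqref{defect}, this shows that $\bar f$ is within $\Lambda T^{1/10}$ of a constant, in $L^1$ of a smaller box.

\smallskip\noindent
\emph{Step 4: $\bar f$ is almost constant near $K$.}
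Shrink $U$ slightly, and mollify $\bar f$ at a scale $1/\Lambda$. Outside the $\eps$-neighborhood of $\Sigma$, the result is within $\Lambda T^{1/10}$ of $\bar f$ in $L^1$, and its gradient is at most $\Lambda T^{1/10}$. Multiply it by a cutoff vanishing on that neighborhood. As $\Sigma$ has codimension at least two, this adds only $O(\eps)$ to the $L^1$ norm of the gradient. By the Poincar\'e inequality, $\bar f$ is within $\Lambda T^{1/10}+C\eps$ of a constant in $L^1(U)$.

Take for $\eps$ a small power of $T$, and cover a connected compact neighborhood $K'$ of $K$ by finitely many such balls. We obtain a constant $a_f$ with
\[\int_{K'}|\bar f-a_f|\,dm\le C\rho^\delta .\]

\smallskip\noindent
\emph{Step 5: back to $f$.}
It remains to compare $\langle\bar f\,dv,\varphi_a\alpha\rangle$ with $\langle f\nu,\varphi_a\alpha\rangle$ in the finitely many charts meeting $K$. Assume $\|\alpha\|_{C^1}\le1$. The fibers $L_v\cap E_a(\frac34)$ form a subanalytic family, so their volumes are bounded. Put $\eps=t_1^{2/5}$, and insert on both sides the cutoff $\chi$ from the proof of Lemma \ref{parts}. This costs $O(\eps^{3/2})$, by Lemma \ref{sard} and \eqref{frost}.

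Up to $O(\sqrt{t_1})$, the first pairing is now
\[\int d\nu_a(v')\int_{|y|\le t_1^{9/20}}dy\ \chi(v'-y)\int_{L_{v'-y}}f(x\cdot w)\,\gamma_{t_1,x}(y)\,\varphi_a\alpha,\qquad v'=\exp(w)\psi(x).\]
By \eqref{locconst} and \eqref{cartan}, we may replace $L_{v'-y}$ by $L_{v'}$, and $\chi(v'-y)$ by $\chi(v')$, at a total cost $O(\sqrt{t_1}/\eps)=O(t_1^{1/10})$. Since $\int\gamma_{t_1,x}(y)\,dy=1$, what remains is the second pairing.
\end{proof}

\begin{proof}[Proof of Theorem \ref{most}]
Let $\alpha$ be a real form supported in a fixed compact neighborhood of $K$, with $\int\Theta\wedge\alpha=0$. Each of the countably many leaves with parameter in the support of $\nu$ lies over a component $Y$ of $Z(\nu)$. Let $f$ be the sign of $\int_Y\alpha$ on such a leaf, and $0$ elsewhere. Proposition \ref{key} gives
\begin{equation}\label{nocancel}
\sum_Ya_Y\Big|\int_Y\alpha\,\Big|\le C\rho^\delta\|\alpha\|_{C^1}.
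\end{equation}

Fix $\alpha_0=\chi_0\omega^k$, where $\chi_0\ge0$ has compact support and is positive near $K$, and normalize it by $\int\Theta\wedge\alpha_0=1$. Put $c_Y=\int_Y\alpha_0$. The fibers have bounded volume, so $\sum a_Yc_Y\le C$. Let $e_Y$ be the supremum of $|\int_Y\alpha-c_Y\int\Theta\wedge\alpha|$ over the forms supported in $K$ with $\|\alpha\|_{C^1}\le1$.

A partition of unity at scale $\eps$ provides $O(\eps^{-C})$ forms $\alpha_j$ of $C^1$ norm $O(1/\eps)$, such that each $\alpha$ as above is uniformly within $C\eps$ of a combination of the $\alpha_j$ with bounded coefficients. Apply \eqref{nocancel} to the forms $\alpha_j-(\int\Theta\wedge\alpha_j)\alpha_0$. We get
\[\sum a_Ye_Y\le C\eps+C\eps^{-C}\rho^\delta .\]
For a suitable $\eps$ this is at most $\rho^{3\delta'}$, with $\delta'>0$. Hence the components with $e_Y>\rho^{\delta'}c_Y$ satisfy $\sum a_Yc_Y\le\rho^{2\delta'}$. The other components meeting $K$ are $\rho^{\delta'}$-equidistributed on $K$. As $\vol(Y\cap K)\le Cc_Y$, the theorem follows.
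\end{proof}

\begin{proof}[Proof of Theorem \ref{real}]
A small multiple of $dv$ is $\rho$-spread for all small $\rho$. Letting $\rho\to0$ in Proposition \ref{key} shows that every bounded Borel function constant on the leaves is constant $m$-almost everywhere. This is ergodicity. In particular the union of the leaves meeting a given non-empty open set has full measure. So the parameters of the non-dense leaves form a null set in $X$. By Sard's theorem, so do the critical values of $\psi$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{final}
We need a moving subdatum, and spread measures of controlled height.

\begin{lem}\label{group}
Condition \textup{(c)} of Definition \ref{moving} holds if $\M$ is semisimple. It also holds if $\G$ is $\QQ$-simple and $\dim D_M$ is positive and maximal among the strict Hodge subdata.
\end{lem}

\begin{proof}
If $\M$ is semisimple, the generator of the Hodge circle at $o$ lies in $\fm_1$. So $\fz$ commutes with it, and is of type $(0,0)$.

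In the second case, suppose that $\M$ is not semisimple. Replace it by the centralizer of its connected center. This is a strict subgroup, so by maximality $D_M$ and $\fm_1$ do not change. Now $\M$ has maximal rank. Write $\operatorname{Lie}\M^\der_\RR=\fm_1\oplus\fm_2$, with $\fm_2$ of type $(0,0)$, and suppose that $\fz^p\ne0$ for some $p\ne0$.

If $\fm_2$ centralizes $\fz^p$, the identity component of the normalizer of $\M^\der$ gives a subdatum with a larger domain. It is strict because $\G$ is simple. This contradicts maximality.

Otherwise, let $\mathbf T\subset\M_\RR$ be a maximal torus through which $o$ factors. It is compact, and maximal in $\G_\RR$. Some root $\beta$ occurring in $\fz^p$ is not orthogonal to some root $\alpha$ of $\fm_2$. The reflection $s_\beta$ fixes the roots of $\fm_1$, and sends $\alpha$ to a root of non-zero Hodge degree. Represent $s_\beta$ by $\dot s\in\G(\CC)$. Complex conjugation acts by $-1$ on the characters of $\mathbf T$, so it commutes with $s_\beta$, and $\dot s^{-1}\overline{\dot s}\in\mathbf T(\CC)$. Thus $\dot s\M$ is a real point of $\G/\M$. Its stabilizer contains $\mathbf T$ and has more roots of non-zero degree than $\M$. Hence the orbit of $o$ under this stabilizer has larger dimension than $D_M$.

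Since $\M$ is connected, $(\G/\M)(\QQ)$ is dense in $(\G/\M)(\RR)$, by Borovoi's real approximation theorem \cite{Bo}. The $G$-orbit of $\dot s\M$ is open, so it contains a rational point. The stabilizer of that point is a strict Hodge subdatum with a larger domain, again a contradiction.
\end{proof}

After a further finite \'etale cover, the monodromy lies in the image $\Gamma\subset G$ of a product of congruence subgroups of the simply connected covers of the $\G_i$.

\begin{lem}\label{hecke}
Let $(\M,D_M)$ be moving. There are $g_0\in\G(\QQ)\cap G$, a number $\kappa>0$, and $\Gamma$-invariant discrete measures $\nu_j$ supported on $(\Gamma g_0\Gamma)^jv_0$, which converge vaguely to a positive multiple of $dv$ and are $e^{-\kappa j}$-spread for large $j$.
\end{lem}

\begin{proof}
Each $\G_i(\RR)$ is non-compact. So there is $g_0$ whose normalized Hecke operator $\mathsf T$ has norm less than $1$ on the functions of mean zero in $L^2(\Gamma\backslash G)$; see \cite{COU} and \cite{GMO}. The center of $M$ is compact, so $\Gamma_M=\Gamma\cap M$ is a lattice in $M$. Let $\nu_0$ be the image in $X$ of the counting measure on $\Gamma/\Gamma_M$. It is locally finite because $H/M$ is compact. Put $\nu_j=\mathsf T^j\nu_0$.

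For $\phi\in C_c^\infty(X)$, choose $\phi_1\in C_c^\infty(G)$ with $\phi(gv_0)=\int_M\phi_1(gh)\,dh$, and put $F=\sum_{\gamma\in\Gamma}\phi_1(\gamma\,\cdot)$. Unfolding gives
\[\int\phi\,d\nu_j=\int_{\Gamma_M\backslash M}\mathsf T^jF .\]
The operator $\mathsf T$ does not increase the sup norm or the Lipschitz norm. So exponential convergence in $L^2$ gives exponential pointwise convergence wherever the injectivity radius is at least $e^{-\kappa_1j}$, for $\kappa_1$ small. By reduction theory, the rest of $\Gamma_M\backslash M$ has exponentially small volume. Thus, for some $C_1,\kappa_2>0$,
\[\int\phi\,d\nu_j=C_1\int\phi\,dv+O\big(e^{-\kappa_2j}\|F\|_{C^1}\big).\]
If $\|g\|\le1/\rho$, the indicator function of $gB(v_0,\rho)$ has a majorant $\phi$ with $\int\phi\,dv\le C\rho^d$ and $\|F\|_{C^1}\le\rho^{-C}$. Take $\rho=e^{-\kappa j}$ with $\kappa$ small, and divide $\nu_j$ by a constant.
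\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We prove the factorwise statement, which contains the non-product case. By Theorem \ref{KO} and its factorwise form, we may assume that the factorwise positive dimensional strict special subvarieties are Zariski-dense. The conclusion descends along finite \'etale covers, by pushing forward the subvarieties and $\Theta$. So we pass to such covers freely.

\smallskip\noindent
\emph{Step 1: a moving subdatum.}
Let $Y$ be one of these subvarieties, and let $\M_Y\subsetneq\G$ be the image of its generic Mumford--Tate group. By Goursat's lemma, either $\M_Y$ has strict image in some $\G_i$, or its image in some $\G_i\times\G_l$ is the graph of an isomorphism. The factors involved are non-constant on $S$. Indeed, $\M_Y$ surjects onto the product of the constant factors, and a graph between a constant and a non-constant factor would force the latter to contract $Y$.

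One factor, or one pair of factors, occurs for a Zariski-dense set of $Y$. Let $\G'$ be this factor or the product of this pair. Let $\VV'$ be the variation given by its adjoint representation, and $n'$ its period dimension. Special subvarieties for $\VV'$ are special for $\VV$.

The geometric Zilber--Pink theorem implies that the atypical factorwise positive dimensional special subvarieties for $\VV'$ are not Zariski-dense; see \cite[Theor.~3.1]{BKU}, and \cite[\S5.3]{Kh} for the factorwise formulation. So the special closure for $\VV'$ of one of our $Y$ is typical. Its period dimension is then $n'-c>0$, where $c>0$ is the codimension of its Hodge subdatum.

If $\G'$ has two factors, this subdatum is a graph, hence is moving. If $\G'$ is simple, any strict subdatum of minimal codimension is moving, by Lemma \ref{group}. Let $(\M,D_M)$ be the moving subdatum so obtained, and $\Theta$ its form.

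\smallskip\noindent
\emph{Step 2: equidistribution and height.}
Enlarge $K$ to a compact neighborhood, and take $\nu_j$ as in Lemma \ref{hecke}. By vague convergence, the volume of $Z(\nu_j)$ in $K$ is bounded below. By Theorem \ref{most}, for large $j$ some component $Y_j$ of $Z(\nu_j)$ is $e^{-\kappa\delta j}$-equidistributed on $K$.

The reductive group $\M$ is the stabilizer of an integral vector $\lambda_0$ in a representation of $\G'$. This representation is a summand of some $\WW$. Choose an integer $b\ge2$ such that $bg_0$ preserves a $\Gamma$-stable lattice containing $\lambda_0$. Then $Y_j$ is a component of the locus of an integral class $b^jg\lambda_0$, with $g\in(\Gamma g_0\Gamma)^j$. Its height is therefore at most $Cb^{2j}$. Given $N$, take the largest $j$ with $Cb^{2j}\le N$. Then $Y_j$ is $N^{-\delta}$-equidistributed on $K$, for a new $\delta>0$.

The form $\Theta$ is analytic and non-zero, so $\Theta\wedge\omega^k$ gives mass at least $r^C$ to each ball of small radius $r$ centered in $K$. Testing against bump forms shows that $Y_j$ passes within $N^{-\delta'}$ of every point of the original $K$, for some $\delta'>0$.

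\smallskip\noindent
\emph{Step 3: positive dimension.}
Let $\Phi_l$ be a non-constant factor of the period map of $\VV$, and let $\omega_l$ be an invariant positive $(1,1)$-form on $D_l$. We claim that $\Theta\wedge\Phi_l^*\omega_l\wedge\omega^{k-1}$ does not vanish on the interior of $K$.

If it did, $\Phi_l$ would be constant on a leaf germ $L$ through a very general point. Then $L$ would lie in a fiber of $\Phi_l$. This fiber is a strict weakly special, hence algebraic, subvariety of $S$, and it is smooth at that point. The germ $L$ would have codimension less than $c$ in it. This contradicts Lemma \ref{ax}, applied to the restriction of $\VV'$ to the smooth locus of the fiber.

By equidistribution, $\Phi_l$ is therefore not constant on $Y_j$ for large $j$. So $Y_j$ is factorwise positive dimensional. It is strict because $c>0$.
\end{proof}

\end{document}
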